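\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fN}{\mathfrak N}
\newcommand{\tM}{\widetilde M}
\newcommand{\ev}{{\rm ev}}
\newcommand{\vir}{{\rm vir}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Res}{Res}

\title{Virasoro Constraints For K\"ahler Manifolds}
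\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In \cite{EHX}, Eguchi, Hori and Xiong wrote down differential operators
$L_{-1},L_0,L_1,\ldots$ obeying the Virasoro relations, and predicted that they
annihilate the generating function of the Gromov-Witten invariants of a Fano
manifold. With a modification due to S. Katz, which brings in the Hodge
decomposition, the prediction was extended in \cite{EJX} to all compact K\"ahler
manifolds. We prove it in this generality and in all genera. We deduce it from an
identity which holds for curves in an arbitrary complex manifold.

Let $X$ be a connected compact K\"ahler manifold of complex dimension $d$. The stack
$\overline{\mathcal M}_{g,n}(X,\beta)$ of stable maps is a compact complex analytic
Deligne-Mumford stack. The construction of \cite{LiT} and \cite{BF}, carried out in
the analytic category (see \cite[Appendix A]{P}), gives it a virtual class. The
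{\it correlators} of classes $\gamma_i\in H^*(X,\C)$ are
\[
\langle\tau_{m_1}(\gamma_1)\cdots\tau_{m_n}(\gamma_n)\rangle_g
=\sum_\beta q^\beta\int_{[\overline{\mathcal M}_{g,n}(X,\beta)]^{\vir}}
\prod_i\psi_i^{m_i}\,\ev_i^*\gamma_i ,
\]
where $\psi_i$ is the cotangent line class at the $i$-th marking. Choose a basis
$\phi_\alpha\in H^{p_\alpha,q_\alpha}(X)$ with $\phi_1=1$, and variables $t^\alpha_m$
of the same parity as $\phi_\alpha$. The {\it partition function} is
\[
Z=\exp\sum_{g\ge0}\lambda^{2g-2}
\Big\langle\exp\sum_{m,\alpha}t^\alpha_m\tau_m(\phi_\alpha)\Big\rangle_g .
\]
The operators $L_k$ are recalled in section~\ref{sec:op}.

\begin{conj}[Eguchi-Hori-Xiong, Eguchi-Jinzenji-Xiong, Katz]\label{conj}
For every compact K\"ahler manifold, $L_kZ=0$ for all $k\ge-1$.
\end{conj}

For a point this is the theorem of Witten and Kontsevich \cite{Wi}, \cite{Ko}. The
genus zero part is due to Liu and Tian \cite{LT}; see also \cite{DZ} and \cite{Ge}.
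In all genera, the conjecture was proved for semisimple quantum cohomology by
Givental and Teleman \cite{Gi}, \cite{T}, and for curves by Okounkov and
Pandharipande \cite{OP}. Further cases are treated in \cite{CGT}, \cite{GZZ},
\cite{O} and \cite{GWY}. Most recently, Liu and Wang \cite{LW} presented a proof,
generated by ChatGPT, for all smooth projective varieties. Our main result is

\begin{thm}\label{thm:main}
Conjecture~\ref{conj} is true, in every genus and with arbitrary insertions.
\end{thm}

The statement behind this theorem involves no K\"ahler form. Let $X$ be any complex
manifold of dimension $d$. Let $M$ be a compact union of connected components, of
virtual dimension $v$, of the stack of $n$-pointed genus $g$ stable maps to $X$. Let
$\pi:C\to M$ be the universal curve, with dualizing sheaf $\omega$, sections $S_i$
and map $f:C\to X$. Let $\tM$ be the stack of stable maps with two more markings $+$
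and $-$, whose domain becomes connected of genus $g$ when these are glued. Put
$\ev=(\ev_+,\ev_-):\tM\to X\times X$. The maps in $M$ with a chosen node and an
ordering of its branches form a compact open part $M'$ of $\ev^{-1}(\Delta)$, where
$\Delta$ is the diagonal. The class of the diagonal has components
\[
\Delta^p\in H^d_\Delta(X\times X,\Omega^p\boxtimes\Omega^{d-p}),\qquad 0\le p\le d,
\]
and $\ev^*\Delta^p$ will denote the part of the pull-back supported on $M'$. Put
$s=(3-d)/2$, and let $[x]^k_j$ be the coefficient of $\epsilon^j$ in
$\prod_{h=0}^k(x+h+\epsilon)$. Define
\begin{align}
P_k(\rho,\psi)&=\prod_{h=0}^k\big(\rho+(s+h)\psi\big),\label{eqn:P}\\
W_k&=\sum_{p=0}^d\ \sum_{i+j+l=k-1}(-1)^l\,[p+s-l-2]^k_j\;
\psi_+^i\psi_-^l\;\ev_+^*c_1(X)^j\;\ev^*\Delta^p.\label{eqn:W}
\end{align}

\begin{thm}\label{thm:local}
Let $k\ge1$ and $\gamma_i\in H^{q_i}(X,\Omega^{p_i})$. Suppose that
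$\Gamma=\prod_i\psi_i^{m_i}\ev_i^*\gamma_i$ has bidegree $(v-k,v-k)$, and let
$A=(f^*\det T_X)\big(-\sum_i(m_i+p_i-1)S_i\big)$. Then
\begin{equation}\label{eqn:local}
\int_M\Gamma\cdot\pi_*P_k\big(c_1(A),c_1(\omega)\big)
+\frac12\int_{\tM}\Gamma\cdot W_k=0 ,
\end{equation}
where the integrals are the virtual integrals of Dolbeault classes constructed in
section~\ref{sec:int}.
\end{thm}

\noindent{\bf Remark}: {\it

(1) Theorem~\ref{thm:main} does not follow from the projective case by deformation.
In every dimension $d\ge4$ there are compact K\"ahler manifolds which are not
homotopy equivalent to projective ones \cite{V}.

(2) In Theorem~\ref{thm:local}, $X$ need not be compact or symplectic, and $M$ may be
a single component. As a consequence, Theorem~\ref{thm:main} remains true when
$\beta$ records a connected component of the space of effective $1$-cycles instead of
a homology class. This refines the conjecture for projective varieties as well.

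(3) No earlier case of the constraints with $k\ge1$ is used, not even the case of a
point.

(4) The invariants are always those of the complex analytic virtual class. We make no
claim about non-integrable almost complex structures.
}

\medskip
The proof runs as follows. The tangent complex of $M$ is the direct image of a
complex $\cN$ on $C$, and the virtual integral is the trace of a cofactor map. The
cofactor map still makes sense when $\cN$ is tensored with $\cO(x'-x)$, where $x$ and
$x'$ are nearby points of the curve. This extends the integral to a functional $\Phi$
on a larger cohomology group. The first term of (\ref{eqn:local}) is the value of
$\Phi$ on a class supported on $x'=x$. When both points run into a node, $\cO(x'-x)$
becomes a flat bundle with some holonomy $y$ through the node, and $\Delta^p$ is
weighted by $y^{-p}$. This is how the Hodge grading enters the second term. The two
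classes are related by one explicit meromorphic kernel, formula (\ref{eqn:kernel}),
in the manner of Bott's residue theorem \cite{B}.

The work closest to ours is \cite{LW}, and the outline of the argument is the same as
there. In particular that paper contains the reformulation in Lemma~\ref{lem:reform},
the cofactor map, the tensoring of $\cN$ with bundles on the curve, and the treatment
of descendants through the fibres of $\cN$ at the markings. It also contains the idea
of evaluating one trace both on the universal curve and on the partial normalization.
We claim no novelty for these, although we prove all that we need of them. We add two
things. First, for a non-projective target we have no smooth ambient space for $M$
and no global resolution of its obstruction theory. We therefore construct the trace
intrinsically, and identify it with the virtual integral by blowing up $M$ until it
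is empty. Second, \cite{LW} proves the $L_2$ constraint and then takes commutators,
whereas the kernel (\ref{eqn:kernel}) gives every $L_k$ directly, on each component
separately.

Section~\ref{sec:int} constructs the integral and compares it with the virtual class.
Section~\ref{sec:op} recalls the operators and rewrites the constraints.
Section~\ref{sec:twist} defines $\Phi$ and computes it on two kinds of classes, and
section~\ref{sec:res} proves the identity between these classes. The two theorems are
deduced in section~\ref{sec:end}.

\section{Integration on derived orbifolds}\label{sec:int}

\subsection{Notation and conventions}

Pull-backs, direct images, tensor operations and fibre products are derived.
Determinant lines are graded, and signs follow the Koszul rule. Powers of $2\pi i$
are normalized so that Chern classes and Gysin maps in Hodge cohomology agree with
the topological ones.

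We use the derived complex analytic geometry of \cite{PY1}. A {\it derived orbifold}
is a separated derived analytic Deligne-Mumford stack which is, \'etale locally, the
derived zero locus of a holomorphic section of a vector bundle on a manifold. We
write $T_M$ for its tangent complex and $K_M=\det T_M^\vee$. Its dimension is the
rank of $T_M$. We use the standard properties of its virtual class $[M]^{\vir}$
(\cite{BF}, \cite{Kh}, \cite{P}), in particular the formula
$i_*[Z]^{\vir}=c_{\rm top}(E)\cap[M]^{\vir}$ for the derived zero locus $Z$ of a
section of a bundle $E$.

A {\it two-term complex} is a perfect complex of Tor amplitude $[0,1]$. Such
complexes are classified by a smooth classical algebraic higher stack, whose charts
are the affine spaces of matrices $E^0\to E^1$. Two charts are locally related by
changes of bases and by adding identity blocks. The same holds for exact triangles of
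two-term complexes, with block triangular matrices. For fixed ranks these stacks are
connected, so every invertible function on them is constant.

\subsection{Cofactors and traces}

\begin{lem}[{cf. \cite[Lemma 4.1]{LW}}]\label{lem:cof}
For a two-term complex $T$ of rank $v\ge0$ there is a map
$\cof_T:\bigwedge^vT^\vee\to\det T^\vee$, which commutes with base change and is the
identity for vector bundles. If $T'\to T\stackrel{h}{\to}N$ is a triangle and $N$ is
a vector bundle of rank at most $v$, then
$\cof_{T'}(\alpha)=\cof_T(\alpha\wedge\det h)$.
\end{lem}
{\bf Proof}: Work on the classifying stacks. The source lies in degrees $\le0$ and
the target is a sheaf, so maps can be defined and compared on $H^0$ and on charts.
For $T=[E^0\stackrel{u}{\to}E^1]$, take the wedge product with all the rows of $u$.
This kills the rows of $u$, and is unchanged by changes of bases and by identity
blocks. The last assertion follows from $T'=[E^0\to E^1\oplus N]$. $\Box$

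\medskip
Let $i:Z\to Y$ be an unramified map of derived orbifolds, that is, locally a closed
immersion. Then $N=\cone(T_Z\to T_Y)$ is a two-term complex. Let $e$ be its rank, and
put $i^!=R\mathcal{H}om_{i^{-1}\cO_Y}(\cO_Z,i^{-1}(\cdot))$. The method of the next
lemma is known in algebraic geometry; see \cite{GR} and the introduction of
\cite{HKR}.

\begin{lem}\label{lem:pure}
There is an isomorphism $i^!\cO_Y\cong\det N[-e]$. It is compatible with base change,
and with composition up to a constant which depends only on the ranks.
\end{lem}
{\bf Proof}: Locally $i$ is an inclusion $\{\kappa=0\}\subset\{h\kappa=0\}$ in a
manifold $U$, where $\kappa$ is a vector and $h$ a matrix of holomorphic functions.
The deformation to the normal bundle \cite{HKR} is a functorial construction on
surjections of derived rings, so it applies to $i^{-1}\cO_Y\to\cO_Z$. It gives a
$\C^*$-equivariant family $Z\times\C\to\mathcal Y$, whose fibre at $t=1$ is $i$ and
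whose fibre at $t=0$ is the zero section of $N$. Locally
\begin{equation}\label{eqn:rees}
\mathcal Y=\{\kappa=t\kappa',\ h\kappa'=0\}\subset U\times\{(t,\kappa')\}.
\end{equation}
Both $Z\times\C$ and $\mathcal Y$ are derived complete intersections in this smooth
space. Their Koszul complexes show that the exceptional pull-back of
$\cO_{\mathcal Y}$ is an invertible graded $\cO_Z[t]$-module, whose formation
commutes with base change. Such a module is induced from its piece of extreme weight.
So its fibres at $1$ and $0$ are canonically isomorphic.

The fibre at $0$ is pulled back from the stack of two-term complexes. On a chart, the
Koszul complexes identify it with $\det E^0\otimes(\det E^1)^{-1}[-e]$, compatibly
with changes of bases and identity blocks. These isomorphisms of shifted line bundles
descend, since the stack is classical.

For $Z\to Y\to Y'$, the two resulting isomorphisms differ by a unit on $Z$. Deforming
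both $Y$ and $Y'$ to the normal bundles of $Z$ extends it to a unit of weight zero in
$\cO_Z[t]$. It therefore equals its value at $t=0$. That value is pulled back from
the stack of triangles, so it is a constant. $\Box$

\medskip
If $i$ is finite and $N$ is a vector bundle, we obtain a {\it Gysin map}
$i_*(i^*\mathcal F\otimes\det N)[-e]\to\mathcal F$. It is natural in $\mathcal F$,
commutes with base change, and is the usual one for manifolds.

\begin{pro}\label{pro:trace}
Every derived orbifold $M$ of dimension $v\ge0$ has a trace
$\Tr_M:H^v_c(M,K_M)\to\C$. It is ordinary integration when $M$ is smooth, and the
traces commute with the Gysin maps above.
\end{pro}
{\bf Proof}: Let $j:M_0\to U$ be a closed immersion of an \'etale chart into a
manifold of dimension $m$. Let $\mathcal C_U$ be the Dolbeault complex of
$(m,\cdot)$-currents on $U$ supported in $M_0$, placed so that it ends in degree
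zero. It computes the algebraic local cohomology of $K_U[m]$ along $M_0$, and the de
Rham complex of all currents supported in $M_0$ computes the topological dualizing
complex of $M_0$ (see \cite{KS}). Hence
\[
\omega_{M_0,U}:=R\mathcal{H}om_{\cO_U}(\cO_{M_0},\mathcal C_U)=j^!K_U[m]
\]
is an invertible $\cO_{M_0}$-module with a map to the topological dualizing complex.

The direct image of currents is strictly functorial. So $\omega_{M_0,U}$, together
with this map, is a functor of the germ of $U$ under $M_0$. It takes closed
embeddings of manifolds to equivalences. Near any point, $U$ contains a submanifold
of minimal dimension containing $M_0$, and every $U\to U'$ embeds this submanifold.
So the functor takes all maps to equivalences. The category of germs has products,
hence is contractible. The local objects therefore glue to an invertible module
$\omega_M$ with a map
\[
H^0_c(M,\omega_M)\to H_0(M,\C)\to\C .
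\]
Using the same $U$ for $Z$ and $Y$ gives $i^!\omega_Y=\omega_Z$, compatibly with
these maps when $i$ is finite. The exterior product of currents gives
$\omega_{M\times M}=\omega_M\boxtimes\omega_M$.

We identify $\omega_M$ by means of the diagonal, as for rigid dualizing complexes
\cite{VdB}. The diagonal of $M$ is unramified with normal complex $T_M$. By
Lemma~\ref{lem:pure},
\[
\omega_M=\Delta_M^!(\omega_M\boxtimes\omega_M)
=\omega_M^{\otimes2}\otimes\det T_M[-v].
\]
Thus $\omega_M\cong K_M[v]$. For manifolds this differs from the obvious isomorphism
by a constant depending only on $v$. We divide by that constant, and this defines
$\Tr_M$.

Given $i:Z\to Y$, factor $Z\to Y\times Y$ through $Z\times Z$ and through $Y$. By
Lemma~\ref{lem:pure}, the isomorphism $i^!\omega_Y=\omega_Z$ becomes an isomorphism
$K_Y\otimes\det N\cong K_Z$ which is pulled back from the stack of triangles
$T_Z\to T_Y\to N$. It is therefore a multiple of the standard one, by a constant
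depending only on the two dimensions. The case of manifolds shows that the constant
is $1$. $\Box$

\medskip
For $\alpha\in H^v_c(M,\bigwedge^vT_M^\vee)$ we now define
\[
\int_M\alpha=\Tr_M\big(\cof_{T_M}(\alpha)\big).
\]

\subsection{Comparison with the virtual class}

We use Hironaka's theorem in the following functorial form (\cite{BM}, \cite{Wl}).
Let $I$ be a coherent ideal on a complex manifold, non-zero on every component. A
{\it step} consists of blowing up a smooth centre contained in the zero set of $I$,
and replacing $I$ by its pull-back divided once by the equation of the exceptional
divisor. Near any compact set there is a finite sequence of steps which ends with the
unit ideal. It can be chosen to commute with local isomorphisms and with closed
embeddings of the ambient manifold. The argument below is similar in spirit to the
comparison of derived and ordinary cobordism in \cite{LS}.

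\begin{pro}\label{pro:compare}
Let $M$ be a compact derived orbifold of dimension $v\ge0$, with a map to a smooth
analytic Artin stack $Y$. Let $a\in\mathbb H^{2v}(Y,\Omega^{\ge v}_Y)$. Then
\[
\int_{[M]^{\vir}}a=\int_Ma ,
\]
where $a$ is sent to $H^{2v}(Y,\C)$ on the left and to $H^v(Y,\Omega^v_Y)$ on the
right.
\end{pro}
{\bf Proof}: Let $\err(M,a)$ be the difference. It has three properties.

(a) It vanishes if $M$ is smooth.

(b) If $Z\subset M$ is the zero locus of a section of a bundle $E$ of rank $e$, then
$\err(Z,a)=\err(M,a\,c_e(E))$. For the virtual class this was recalled above. By
Lemma~\ref{lem:cof} and Proposition~\ref{pro:trace}, $\int_Za$ is the integral over
$M$ of $a$ times the Gysin image of $\det(T_M|_Z\to E)$. This image is pulled back
from the class of the origin in $[\C^e/GL_e]$, which is $c_e$.

(c) Suppose that a compact derived orbifold over $\PP^1\times Y$ has fibre $M$ over
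$\infty$, and that its fibre over $0$ is a sum of two virtual Cartier divisors $M_1$
and $M_2$. Then $\err(M,a)=\err(M_1,a)+\err(M_2,a)$. This follows from (b).

\smallskip
{\it First case.} Let $N$ be a two-term complex on a compact smooth orbifold $Z$ over
$Y$, and let $M=\PP_Z(N)$ be the derived space of lines in $N$. If $N$ is globally a
map of bundles $E^0\to E^1$, then $M$ is the zero locus of a section of $E^1(1)$ on
$\PP(E^0)$, and (a) and (b) apply.

In general we use induction on the largest dimension $h$ of $H^1(N|_z)$, $z\in Z$. If
$h=0$ then $N$ is a bundle. Otherwise let $I$ be the Fitting ideal of the locus where
$h$ is attained. Near this locus $N=[E^0\stackrel{u}{\to}E^1]$ with $E^1$ of rank
$h$, and $I$ is generated by the entries of $u$. Take a smooth centre $Z_0$ in the
zero set of $I$, and blow up $Z_0\times0$ in $Z\times\PP^1$. The fibre over $0$
consists of the exceptional divisor $D$ and the blow-up $Z'$ of $Z$. The cohomology
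sheaves of $N|_D$ are locally free. On the total space put
\[
N'={\rm fibre}\big(N\to H^1(N|_D)[-1]\big),
\]
which is locally $[E^0\to E^1(-D)]$. The map $N'|_D\to N|_D$ factors canonically
through $H^0(N|_D)$, and the fibre of $N'|_D\to H^0(N|_D)$ is a bundle in degree one.
So $N'|_D$ is globally a map of bundles, and (c) gives
\[
\err(\PP_Z(N),a)=\err(\PP_{Z'}(N'),a).
\]
The ideal attached to $N'|_{Z'}$ and $h$ is obtained from $I$ by one step. A
component on which $I=0$ is removed by taking it as the centre. On the others,
finitely many steps make $I$ the unit ideal, and $h$ drops.

\smallskip
{\it General case.} Let $Z$ be a smooth closed substack of $M$. The derived blow-up
${\rm Bl}_ZM$ is obtained from the deformation to the normal bundle \cite{HKR}: in
(\ref{eqn:rees}) it is $\{\kappa'\ne0\}/\C^*$. Thus, if $M$ is locally cut out by a
section of $E$ on $U$, then ${\rm Bl}_ZM$ is cut out on ${\rm Bl}_ZU$ by the same
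section divided once by the exceptional equation. It is again a compact derived
orbifold. Apply (c) to ${\rm Bl}_{Z\times0}(M\times\PP^1)$. Its fibre over $0$ is the
sum of ${\rm Bl}_ZM$ and $\PP_Z(N_{Z/M}\oplus\cO)$. By the first case,
\[
\err(M,a)=\err({\rm Bl}_ZM,a).
\]
Apply Hironaka's theorem to the ideals of $M$ in finitely many charts. By
functoriality the successive centres depend only on the truncation of $M$, so they
glue. After finitely many blow-ups $M$ is empty. $\Box$

\section{Virasoro operators}\label{sec:op}

In this section $X$ is compact K\"ahler and $c_i=c_i(X)$. Write
$[\Delta]=\sum_\alpha\phi_\alpha\otimes\phi^\alpha$, so that $\Delta^p$ is the sum of
the terms with $p_\alpha=p$. Put
\[
b_\alpha=p_\alpha+s-1,\qquad
\tilde t^\alpha_m=t^\alpha_m-\delta_{m,1}\delta_{\alpha,1},\qquad
t_0=\sum_\alpha t^\alpha_0\phi_\alpha .
\]
Let $\partial_m(\gamma)$ be the derivation which inserts $\tau_m(\gamma)$ into the
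correlators. It is zero for $m<0$. A product of two such derivations is read as the
insertion of the two classes in the order written. For $k\ge-1$, the operators of
\cite{EJX} (see also \cite{Ge}) are
\begin{align}
L_k={}&\sum_{m,\alpha,j}[m+b_\alpha]^k_j\;\tilde t^\alpha_m\,
\partial_{m+k-j}(c_1^j\phi_\alpha)\nonumber\\
&-\frac{\lambda^2}{2}\sum_\alpha\sum_{i+j+l=k-1}(-1)^l[b_\alpha-l-1]^k_j\;
\partial_i(c_1^j\phi_\alpha)\,\partial_l(\phi^\alpha)\nonumber\\
&+\frac1{2\lambda^2}\int_Xc_1^{k+1}t_0^2
+\frac{\delta_{k,0}}{24}\int_X(s\,c_d-c_1c_{d-1}).\label{eqn:L}
\end{align}
Fix $k\ge1$, $g$, $\beta$ and insertions $\tau_{m_i}(\gamma_i)$ with
$\gamma_i\in H^{p_i,q_i}(X)$, $1\le i\le n$. Take the coefficient of
$\lambda^{2g-2}q^\beta$ in $(L_kZ)/Z$, differentiate in these $n$ directions, and set
$t=0$. Call the result $\Psi$. The $L_k$ constraint says that all these numbers
vanish.

\begin{lem}[{cf. \cite[Proposition 3.1]{LW}}]\label{lem:reform}
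If $\beta=0$ and $2g-2+n\le0$, then $\Psi=0$. Otherwise, with
$M=\overline{\mathcal M}_{g,n}(X,\beta)$ and $\tM$ of total class $\beta$,
\[
-\Psi=\int_{[M]^{\vir}}\Gamma\cdot\pi_*P_k\big(c_1(A),c_1(\omega)\big)
+\frac12\int_{[\tM]^{\vir}}\Gamma\cdot W_k .
\]
\end{lem}
{\bf Proof}: The shift in $\tilde t^1_1$ inserts $-P_k(\ev_{n+1}^*c_1,\psi_{n+1})$ at
a new marking. In the unstable cases the second line of (\ref{eqn:L}) contributes
nothing. For $(g,n)=(0,2)$ the shift cancels the third line. For $(g,n)=(1,0)$ it
inserts a class of degree $k+1\ge2$ on a space of virtual dimension one. All other
terms are zero.

In the stable case, the second line of (\ref{eqn:L}) gives the integral over $\tM$.
For the first line, identify $\overline{\mathcal M}_{g,n+1}(X,\beta)$ with $C$. Put
$\rho=f^*c_1$, $K=c_1(\omega)$, $S=\sum S_i$ and $\rho_i=\ev_i^*c_1$. On $C$ we have
\[
\psi_{n+1}=K+S,\qquad \psi_{n+1}S_i=0,\qquad
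\psi_i^m=\pi^*\psi_i^m+S_i\,\pi^*\psi_i^{m-1}\quad(m\ge1).
\]
The correction terms in the last formula cancel the terms with $j=k+1$ at the old
markings. With $d_i=m_i+p_i-1$, what remains is the integral of $\Gamma$ times
\[
-\pi_*P_k(\rho,K+S)
+\sum_i\frac{P_k(\rho_i+d_i\psi_i,\psi_i)-P_k(\rho_i,0)}{\psi_i},
\]
where the division is that of polynomials. The sections are disjoint, and on $S_i$ we
have $K=\psi_i$ and $S_i=-\psi_i$. Therefore the sum over $i$ equals
$\pi_*\big(P_k(\rho,K+S)-P_k(\rho-\sum d_iS_i,K)\big)$. Since
$c_1(A)=\rho-\sum d_iS_i$, the lemma follows. $\Box$

\section{Twisted tangent complexes}\label{sec:twist}

From now on $X$, $M$, $k$, $\Gamma$ and $A$ are as in Theorem~\ref{thm:local}. Put
$\ell_i=m_i+p_i$, so that $\sum\ell_i=v-k$.

\subsection{Deformations of stable maps}

We regard $M$ and $\tM$ as derived orbifolds, open in the derived stacks of maps from
prestable curves to $X$. These are representable by \cite[Theorem 1.1]{PY1}, which
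requires an analytic truncation, a cotangent complex, and compatibility with
Postnikov towers. The first is Douady's theorem, and the other two are inherited from
$X$ as in \cite[Section 8]{PY2}. Then $M'$ is open in $\tM\times_{X\times X}X$, and
$M'\to M$ is finite and unramified. Its normal bundle $N$ is the line of smoothings
of the node.

Let $\TT$ be the relative tangent complex of $\pi$. Near a node $z_+z_-=t$,
\[
\TT=\big[\,\cO\,\partial_{z_+}\oplus\cO\,\partial_{z_-}
\xrightarrow{(z_-,\,z_+)}\cO\,\big],
\]
and $\det\TT=\omega^{-1}$. Deformation theory gives
\[
T_M=\pi_*\cN,\qquad \cN=\cone\big(\TT(-\textstyle\sum S_i)\to f^*T_X\big).
\]
The complex $\cN$ has rank $d-1$ and determinant $A\otimes\omega(\sum\ell_iS_i)$. We
have $S_i^*\cN=\ev_i^*T_X\oplus\cO[1]$, and the two components of the restriction
$T_M\to S_i^*\cN$ are $d\,\ev_i$ and $\psi_i$. Hence $\Gamma$ comes from a class in
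\begin{equation}\label{eqn:Gamma}
H^{v-k}\Big(M,\ \bigotimes_i{\textstyle\bigwedge^{\ell_i}}(S_i^*\cN)^\vee\Big).
\end{equation}

Let $\fB$ be the smooth algebraic stack of unmarked prestable curves of genus $g$
with a line bundle. The pair $(C,A)$ defines a map $M\to\fB$, and we replace $\fB$ by
an open substack of finite type containing its image. Let $\pi:\fC\to\fB$ be the
universal curve, $A$ the universal bundle, and $\fN\subset\fC$ the locus of nodes,
which has codimension two. Let $\cA$ be the Atiyah extension of $\TT$ by $\cO$
defined by $A$. At a smooth point, in a coordinate $z$ and a frame of $A$, its
sections are the operators $c\,\partial_z+\rho$ on $A$. We have $T_\fB=\pi_*\cA[1]$.
The first Chern class of a line bundle is a linear function on the shifted tangent
complex $T[-1]$. We choose signs so that it is the eigenvalue of the Lie derivative
on the fibre.

Regard the markings as a map to $[\C/\C^*]^n$. Then $\cN$ is the cone of the
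fibrewise differential of $C\to X\times[\C/\C^*]^n$, and $A$ is pulled back from this
target. Composing with the classifying map to $B\C^*$ gives a map
\begin{equation}\label{eqn:KS}
\cN\to\cA[1],
\end{equation}
whose direct image is the differential of $M\to\fB$.

\subsection{Two nearby points}

Consider a point $x$ of $\fC$ and a point $x'$ infinitely near to it in the same
fibre. Off $\fN$, such pairs form the formal neighbourhood of the diagonal. We extend
this space over $\fN$ logarithmically. Near a node $z_+z_-=t$ we take
\[
x=(u_+,u_-),\qquad x'=(yu_+,\ u_-/y),
\]
where $y-1$ is a formal variable. Multiplying $z_\pm$ by units, or exchanging them,
changes $y$ regularly. So these charts define a bundle of formal discs over $\fC$,
with projection $(x,x')\mapsto x$. Subscripts $x$ and $x'$ will denote pull-back to
the two points. The relative cotangent bundle is $\omega_{x'}$. Near a node, $\omega$
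has the frame $\varpi=dz_+/z_+=-dz_-/z_-$, and $\varpi_{x'}=dy/y$.

Let $\fD$ be the $(k+1)$-st infinitesimal neighbourhood of the diagonal $x'=x$ in
this bundle. Its dualizing sheaf $\omega_\fD$ over $\fB$ consists of the principal
parts along the diagonal, of order at most $k+2$, of sections of
$\omega_{x'}\otimes\omega_x$. The trace of $\fD\to\fB$ is the residue in $x'$
followed by the trace of $\pi$.

On the universal curve over the disc bundle, let $L=\cO(x'-x)$. It is generated by $1$
away from $x$, and near a smooth point $x$ by
\[
e_z=\frac{z-z(x)}{z-z(x')} .
\]
Near a node put $e_\pm=e_{z_\pm}$. The relation $z_+z_-=u_+u_-$ gives
\begin{equation}\label{eqn:e}
e_+=\frac{z_+-u_+}{z_+-yu_+}=\frac{z_--u_-}{yz_--u_-}=\frac{e_-}{y}.
\end{equation}
So $e_+$ is a unit away from $x$, and $L$ is a line bundle generated by $e_+$. On the
diagonal $L=\cO$. Define
\[
E_L=\pi_*(\cA\otimes L),\qquad T_L=\pi_*(\cN\otimes L),\qquad
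\cH=(A\otimes\omega)_{x'}\otimes(A\otimes\omega)_x^{-1}\otimes L_{x'}^{\,d-1}.
\]
Here $T_L$ lives on $\fD_M=\fD\times_\fB M$. It is a nilpotent deformation of $T_M$,
hence a two-term complex of rank $v$.

Suppose now that $x$ is the chosen node over $M'$, and let $\nu$ be the normalization
at this node. Near the node, $H^0(\TT)$ consists of the vector fields on the two
branches which vanish at the node, and $H^1(\TT)=N$. This gives triangles
\[
\cN'\to\cN\to N,\qquad \cN'\to\nu_*\widetilde\cN\to T_X ,
\]
where $\widetilde\cN$ is the analogue of $\cN$ for $\tM$ and the last terms are
supported at the node. By (\ref{eqn:e}), $e_+=1$ on the branch $+$ and $e_+=1/y$ on
the branch $-$. Thus $\nu^*L=\cO$. We trivialize the fibre $L_x=L_{x'}$ by $e_+$.
Tensoring with $L$ and taking direct images, we get triangles
\begin{equation}\label{eqn:tri}
T'_L\to T_L\stackrel{\eta}{\longrightarrow}N,\qquad
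T'_L\to T_{\tM}\xrightarrow{\ d\,\ev_+-\,y\,d\,\ev_-\ }T_X .
\end{equation}
For $y=1$ these are the tangent triangles of $M'\to M$ and $M'\to\tM$. They identify
$\det T_L$ with $\det T_{\tM}\otimes K_X\otimes N$, and hence with $\det T_M$.

\begin{lem}\label{lem:det}
There is an isomorphism on $\fD_M$
\[
\det T_M\otimes\cH\otimes\bigotimes_i(S_i^*L)^{\ell_i}\longrightarrow\det T_L
\]
which is the identity on the diagonal. At the node over $M'$, with $\cH$ trivialized
by $e_+^{d-1}$, it is $y^{1-d}$ times the identification given by (\ref{eqn:tri}).
\end{lem}
{\bf Proof}: Let $B$ be $f^*T_X$ or $\TT(-\sum S_i)$, and let $r$ be its rank. In
both cases we can work over the smooth stack of marked curves with a vector bundle.
Off the nodes, the triangles $B(-x)\to B\to B_x$ and
$B(-x)\to B\otimes L\to(B\otimes L)_{x'}$ give an isomorphism
\begin{equation}\label{eqn:hecke}
\det\pi_*B\otimes(\det B)_{x'}\otimes(\det B)_x^{-1}\otimes L_{x'}^r
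\longrightarrow\det\pi_*(B\otimes L).
\end{equation}
It is the identity on the diagonal, and it extends over the nodes because they have
codimension two. Take the quotient of the two cases. Since
$\cO(S_i)_{x'}\otimes\cO(S_i)_x^{-1}=S_i^*L$, we obtain the required isomorphism.

It remains to show that at a node (\ref{eqn:hecke}) is $y^{-r}$ times the
identification coming from the normalization. Adding the numerators and the
denominators in (\ref{eqn:e}) shows that $L=\cO(D'-D)$, where $D$ and $D'$ are
Cartier divisors near the node which are finite over the base. So the quotient of the
two determinants of cohomology is
$\det\pi_*(B\otimes L|_{D'})\otimes\det\pi_*(B|_D)^{-1}$, and both of its
trivializations depend only on a neighbourhood of the node.

We may therefore take the curve $z_+z_-=t$ in $\PP^1\times\PP^1$, with $B=\cO$ or
$B=\TT(-\infty_+-\infty_-)$. Here $e_+$ generates $L$ globally. For $t\ne0$ the
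complex $B$ is trivial and $B(-x)$ has no cohomology, so (\ref{eqn:hecke}) is induced
by multiplication by $e_+$. By continuity this also holds for $t=0$. In both cases
the normalization presents the cohomology by a complex $\C^2\to\C$, with one
coordinate of $\C^2$ for each branch. Multiplication by $e_+$ acts as $(1,1/y)$ on
$\C^2$, and as the identity on $\C$ because $L_x$ is trivialized by $e_+$. Its
determinant is $1/y$. $\Box$

\subsection{The functional $\Phi$}

Put $\cG=\Sym^kE_L^\vee\otimes\cH\otimes\omega_\fD$. The restrictions
$T_L\to S_i^*\cN\otimes S_i^*L$ turn the class (\ref{eqn:Gamma}) into a class
\[
\Gamma_L\in H^{v-k}\Big(\fD_M,\ {\textstyle\bigwedge^{v-k}}T_L^\vee\otimes
\bigotimes_i(S_i^*L)^{\ell_i}\Big),
\]
and (\ref{eqn:KS}) gives a map $\Sym^kE_L^\vee\to\bigwedge^kT_L^\vee[k]$. By
Lemma~\ref{lem:det}, a class $\zeta\in H^1(\fD,\cG)$ therefore yields
\[
\cof_{T_L}(\Gamma_L\wedge\zeta)\in H^{v+1}(\fD_M,K_M\otimes\omega_\fD).
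\]
Applying the trace of $\fD_M\to M$ and then $\Tr_M$, we get a linear map
\[
\Phi:H^1(\fD,\cG)\to\C .
\]
We evaluate it on two kinds of classes.

The first kind is supported on the diagonal. The total space of $\TT$ over $\fC$ is
normal: near a node it is the hypersurface $u_-\dot z_++u_+\dot z_-=0$. The form
$\theta=dz/\dot z$, dual to the tautological vector field, has a simple pole along
the zero section. We get an extension of graded $\Sym\TT^\vee$-modules
\begin{equation}\label{eqn:ext}
0\to\omega\otimes\Sym\TT^\vee\to
\omega\otimes\Sym\TT^\vee+\theta\,\Sym\TT^\vee\to\cO_\fC\to0 .
\end{equation}
Let $\TT^\vee\to\cK$ be any map, with cone $\cK'$. Tensoring (\ref{eqn:ext}) with
$\Sym\cK$ over $\Sym\TT^\vee$ gives a connecting map
\[
\delta:\Sym^{k+1}\cK'\to\Sym^k\cK\otimes\omega[1].
\]
For the Kodaira-Spencer map we have $\cK=\pi^*T_\fB^\vee[1]$ and
$\cK'=T_\fC^\vee[1]$. Then $\delta$, with the appropriate sign, is the map
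$\Omega_\fC^{k+1}\to\pi^*\Omega_\fB^k\otimes\omega$ which defines integration along
the fibres. Indeed, on charts both are maps of vector bundles, and they agree off
$\fN$. So a class $P\in H^{k+1}(\fC,\Omega^{k+1})$ gives a class
$\delta P\cdot dx'/(x'-x)$ in $H^1(\fD,\cG)$, which we denote again by $\delta P$.
All twists are trivial on the diagonal, so
\begin{equation}\label{eqn:bulk}
\Phi(\delta P)=\int_M\Gamma\cdot\pi_*P .
\end{equation}

The second kind is supported over $\fN$. At a node with ordered branches, $\eta$
comes from a map $\cA\otimes L\to N[-1]$. Near the node, the sections of its fibre
have the form
\begin{equation}\label{eqn:xi}
\xi=e_+\,\big(a_+z_+\partial_{z_+}+a_-z_-\partial_{z_-}+\rho\big).
\end{equation}
The values of $a_+$, $a_-$ and $\rho$ at the node are independent of coordinates and
frames. Let $G(a_+,a_-,\rho;y)$ be a homogeneous polynomial of degree $k-1$ in these
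values, whose coefficients are principal parts at $y=1$ of order at most $k+2$. The
product $\eta\,G$ is a class of degree $-1$ in $\Sym^kE_L^\vee\otimes N$, and
$N=\det N_{\fN/\fC}\otimes\omega$. So the Gysin map from the stack of nodes with
ordered branches takes $\eta\,G\,e_+^{d-1}\,dy/y$ to a class in $H^1(\fD,\cG)$. Let
$[G]$ be one half of this class.

\begin{lem}\label{lem:node}
\[
\Phi([G])=\frac12\sum_{p=0}^d\Res_{y=1}\ y^{-p}\,dy
\int_{\tM}\Gamma\cdot G\big(\psi_+,\,y\psi_-,\,\ev_+^*c_1(X);\,y\big)\,
\ev^*\Delta^p .
\]
\end{lem}
{\bf Proof}: The Gysin map of $\fN\subset\fC$ followed by the trace of $\pi$ is the
Gysin map of $\fN\to\fB$. By Proposition~\ref{pro:trace} and Lemma~\ref{lem:det},
\[
\Phi([G])=\frac12\Res_{y=1}\ y^{1-d}\,\frac{dy}{y}\,
\Tr_{M'}\cof_{T_L}(\Gamma_L\,G\wedge\eta),
\]
where the determinants are now identified by (\ref{eqn:tri}).

Under $\nu^*L=\cO$, the section (\ref{eqn:xi}) becomes $a_+z_+\partial_{z_+}+\rho$ on
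the branch $+$ and $y^{-1}(a_-z_-\partial_{z_-}+\rho)$ on the branch $-$. So the
functions $a_+$, $a_-$, $\rho$ on $T'_L[-1]$ are the pull-backs of $\psi_+$,
$y\psi_-$, $\ev_+^*c_1(X)$ from $T_{\tM}[-1]$. Likewise $\Gamma_L$ is the pull-back
of $\Gamma$. Applying Lemma~\ref{lem:cof} to both triangles in (\ref{eqn:tri}), we
get
\[
\cof_{T_L}(\Gamma_L\,G\wedge\eta)=\cof_{T'_L}(\Gamma\,G)
=\cof_{T_{\tM}}\big(\Gamma\,G\wedge\det(d\,\ev_+-y\,d\,\ev_-)\big).
\]
Finally apply Proposition~\ref{pro:trace} to $M'\to\tM$, whose Gysin map is pulled
back from that of $\Delta\subset X\times X$. For $y=1$ the Gysin image of the last
determinant is the class of the diagonal. For general $y$, the component of the
determinant in $\Omega^p\boxtimes\Omega^{d-p}$ is multiplied by $y^{d-p}$. Its image
is therefore $\sum_py^{d-p}\ev^*\Delta^p$. $\Box$

\section{A residue identity on the universal curve}\label{sec:res}

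This section takes place on the algebraic stack $\fB$, and $X$ enters only through
the number $d$. Our aim is to show that $\delta P_k(c_1(A),c_1(\omega))$ is a class
of the second kind.

\subsection{Functions of germs}

By Serre duality $E_L^\vee=\pi_*(\cA^\vee\otimes L^{-1}\otimes\omega)[1]$. Taking
cohomology with supports along the section $x$, define
\[
\cK_L=\pi_*R\Gamma_x(\cA^\vee\otimes L^{-1}\otimes\omega)[1],\qquad
\cV=\Sym^k\cK_L\otimes\cH\otimes\omega_\fD .
\]
There is a natural map $\cV\to\cG$. Off $\fN$, $\Sym\cK_L$ is the sheaf of polynomial
functions of the jets at $x$ of a section
\[
\xi=e_z\,(c\,\partial_z+\rho)
\]
of $\cA\otimes L$. The class $[G]$ was built from maps supported at the node, so it
comes from a class in $H^1_\fN(\fD,\cV)$, which we denote in the same way.

Near a node, let $R$ be the polynomial ring over $\cO_\fD$ in a variable $\sigma$ and
in the coefficients of two formal functions $a_+$ and $\rho$ on $z_+z_-=t$. We
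complete each graded piece of $R$ along $u_+=u_-=0$. Put $a_-=\sigma-a_+$, and let
$\partial=z_+\partial_{z_+}-z_-\partial_{z_-}$ be the derivation dual to $\varpi$.

\begin{lem}\label{lem:germ}
The completion of $\Sym\cK_L$ along $\fN$ is $R/(u_+u_-\sigma)$, with $\xi$ given by
(\ref{eqn:xi}). A class in $H^1_\fN(\fD,\cV)$ is determined by its images in these
completions. If $Q_\pm\in R$ satisfy $Q_--Q_+=\sigma G$, then the section equal to
$Q_\pm$ on $u_\pm\ne0$ has as its coboundary, up to a fixed sign, the Gysin image of
$\eta\,G|_\fN$.
\end{lem}
{\bf Proof}: Modulo any power of $(u_+,u_-)$, the support of $x$ is the node. So
$\cK_L$ becomes the continuous dual of the complex of sections of $\cA\otimes L$ on
the formal neighbourhood of the node. The sections (\ref{eqn:xi}) for which
$\sigma=a_++a_-$ is a function on the base have differential $t\sigma$. Together with
the functions on the base in degree one, they form a subcomplex. At $t=0$ the
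quotient complex is
\[
\C[[z_-]]\,\partial_{z_+}\oplus\C[[z_+]]\,\partial_{z_-}\longrightarrow
z_-\C[[z_-]]\oplus z_+\C[[z_+]],
\]
which is acyclic. As $t$ is nilpotent, the inclusion is a homotopy equivalence.

Hence the completion of $\Sym\cK_L$ is the Koszul complex
$[R\,\eta\xrightarrow{u_+u_-\sigma}R]$. The values at $x$ of the derivatives
$\partial^i$ of the components of $\xi$ are sections of $\cK_L$ on the whole chart.
So on $u_\pm\ne0$ the jets of $\xi$ at $x$ are computed from (\ref{eqn:xi}), as
claimed.

Local cohomology along $\fN$ is unchanged by completion, and that of $R$ lies in
degree two. So the local cohomology sheaves of $\cV$ vanish in degrees $\le0$, and
$H^1_\fN(\fD,\cV)$ is the space of sections of the first one. This gives the second
assertion. In the \v Cech complex of the cover $u_\pm\ne0$, the coboundary of
$(Q_+,Q_-)$ is $\pm\eta\,G/(u_+u_-)$, which is the third. $\Box$

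\medskip
Let $\cK$ be the restriction of $\cK_L$ to the diagonal. The value of the vector
field at $x$ gives a map $\TT^\vee\to\cK$ which lifts the Kodaira-Spencer map. Its
cone $\cK'$ maps to $T_\fC^\vee[1]$. Off $\fN$ we have $\Sym\cK'=\Sym\cK/(c(x))$. The
completion along $\fN$ is the quotient of $R|_{y=1}$ by the regular sequence
$u_+a_+(x)$, $u_-a_-(x)$.

\begin{lem}\label{lem:chern}
The classes $c_1(A)$ and $c_1(\omega)$ on $\fC$ come from global sections of $\cK'$.
Off $\fN$ these sections are $\rho(x)$ and $c'(x)$. In the completion along $\fN$
they are $\rho(x)$ and $\partial a_+(x)$.
\end{lem}
{\bf Proof}: Off $\fN$, $\rho(x)$ and $c'(x)$ are the eigenvalues on $A_x$ and
$\omega_x$ of an operator $\xi$ with $c(x)=0$. So they are well defined and represent
the Chern classes. On $u_\pm\ne0$ we have $c=z_\pm a_\pm$ and
$c'=a_\pm+\partial a_+$, since $\partial a_-=-\partial a_+$. Thus the two
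descriptions agree. The completion of $\cK'$ is a complex of flat modules in degrees
$-1$ and $0$, so its local cohomology vanishes in degrees $\le0$. The sections
therefore extend uniquely over $\fN$. They still represent the Chern classes, because
$H^1_\fN(\fC,T_\fC^\vee)=0$. $\Box$

\subsection{The kernel}

We work off $\fN$ and invert $c(x)$. Write $x$ and $x'$ also for the values of the
coordinate $z$. The line bundle
\[
\cH\otimes\omega_{x'}\otimes\omega_x
=A_{x'}\otimes A_x^{-1}\otimes\omega_{x'}^2\otimes L_{x'}^{d-1}
\]
has the frame $(dz)^2e_z^{d-1}$, where the frame of $A$ is left implicit. Define a
Laurent series in $x'-x$, homogeneous of degree $k$ in $\xi$, by
\begin{equation}\label{eqn:kernel}
\Theta=(-1)^{k+1}(k+1)!\ \frac{c(x)^k}{(x'-x)^{k+2}}
\left(\frac{c(x)}{c(x')}\right)^{s}
\exp\left(-\int_x^{x'}\frac{\rho}{c}\,dz\right)(dz)^2e_z^{d-1}.
\end{equation}
Its principal part is a section of $\cV[1/c(x)]$.

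\begin{lem}\label{lem:kernel}
The series $\Theta$ is independent of the coordinate and of the frame of $A$. Modulo
$\cV$,
\[
\Theta\equiv P_k\big(\rho(x),c'(x)\big)\,\theta\,\frac{dx'}{x'-x},\qquad
\theta=\frac{dx}{c(x)} .
\]
\end{lem}
{\bf Proof}: The line spanned by $\xi$ in $\cA$ is a connection on $A$. The
exponential is its parallel transport from $x$ to $x'$, so it is an intrinsic section
of $A_{x'}\otimes A_x^{-1}$.

After inverting $x'-x$, the polar coefficient identifies $L_{x'}$ with
$\omega_{x'}^{-1}$ and $e_z$ with $(x'-x)\partial_z$. The meromorphic vector field
$e_zc\,\partial_z$ has a zero at $x$ and a pole at $x'$. Its derivative at the zero
is $-J_0$ and its leading coefficient at the pole is $J_\infty$, where
\[
J_0=\frac{c(x)}{x'-x},\qquad J_\infty=c(x')\,(x'-x)\,\partial_z^{\otimes2}.
\]
Both are intrinsic. Since $d-1=2-2s$, the remaining factors of $\Theta$ are a
constant times $J_0^{k+s}J_\infty^{-s}$. This proves that the square of $\Theta$ is
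intrinsic. The leading term of $\Theta$ is intrinsic too, so $\Theta$ itself is.

Let $\chi(x')$ be the product of the ratio to the power $s$ and the exponential in
(\ref{eqn:kernel}). As a function of $z=x'$ it satisfies
$c\chi'+(\rho+sc')\chi=0$ and $\chi(x)=1$. Hence $\chi^{(j)}=r_j\,c^{-j}\chi$, where
the $r_j$ are polynomials in the jets, with
\[
r_0=1,\qquad r_{j+1}=c\,r_j'-\big(\rho+(s+j)c'\big)r_j .
\]
Only the Taylor coefficients with $j\le k+1$ enter the principal part. For $j\le k$
the factor $c(x)^k$ clears the denominator. For $j=k+1$ we have
$r_{k+1}\equiv(-1)^{k+1}P_k(\rho,c')$ modulo $c$. $\Box$

\subsection{The contribution of the nodes}

\begin{pro}\label{pro:res}
In $H^1(\fD,\cG)$ we have $\delta P_k\big(c_1(A),c_1(\omega)\big)=[G_k]$, where
\[
G_k=(-1)^k(k+1)!\,\frac{y^{2-s}}{(y-1)^{k+2}}
\sum_{i+j+l=k-1}\frac{(-\log y)^j}{j!}\,\rho^j\,a_+^i\,(-a_-)^l .
\]
\end{pro}
{\bf Proof}: By Lemma~\ref{lem:chern}, $P_k$ defines a global section of
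$\Sym^{k+1}\cK'$, so the left side comes from a class $\delta P_k\in H^1(\fD,\cV)$.
This class is the obstruction to lifting $P_k$ to the extension of $\Sym^{k+1}\cK'$
by $\cV$ induced by (\ref{eqn:ext}). By Lemma~\ref{lem:kernel}, $\Theta$ is such a
lift off $\fN$. It therefore refines $\delta P_k$ to a class in $H^1_\fN(\fD,\cV)$,
and by Lemma~\ref{lem:germ} we may compute this class in the completion at a node.
There all the complexes concerned are sheaves, and
$P_k(\rho(x),\partial a_+(x))\,\theta\,dy/(y-1)$ is a lift of $P_k$ defined across
$\fN$. Our class is the coboundary of the difference of the two lifts.

We write this difference in the frame $\varpi^2e_+^{d-1}$. For a function $a$, put
\begin{align*}
Q(a)={}&(-1)^{k+1}(k+1)!\,\frac{y^{2-s}\,a(x)^k}{(y-1)^{k+2}}
\left(\frac{a(x)}{a(x')}\right)^{s}
\exp\left(-\int_x^{x'}\frac{\rho}{a}\,\varpi\right)\\
&-\frac{P_k(\rho(x),\partial a(x))}{(y-1)\,a(x)} ,
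\end{align*}
taken modulo terms regular at $y=1$.

On $u_+\ne0$ use the coordinate $z_+$. Then $c=z_+a_+$, $x'-x=(y-1)u_+$,
$(dz_+)_{x'}=yu_+\varpi$ and $\theta=\varpi/a_+(x)$. Substituting in
(\ref{eqn:kernel}), we find that the difference is $Q_+=Q(a_+)$. In particular, by
Lemma~\ref{lem:kernel}, $Q(a)$ is a polynomial in the values at $x$ of $\partial^ia$
and $\partial^i\rho$, $i\ge0$.

On $u_-\ne0$ use the coordinate $z_-$. By (\ref{eqn:e}), the same calculation applies
with $y$, $a_+$, $\rho$, $\varpi$, $e_+$ replaced by $1/y$, $a_-/y$, $\rho/y$,
$-\varpi$, $ye_+$. The factor in front becomes
\[
\frac{y^{s-2}\,(a_-/y)^k\,y^{d-1}}{(1/y-1)^{k+2}}
=\frac{y^{2-s}\,(-a_-)^k}{(y-1)^{k+2}},
\]
again because $d-1=2-2s$. Also $\theta=-\varpi/a_-(x)$. So the difference is
$Q_-=Q(-a_-)=Q(a_+-\sigma)$.

By Lemma~\ref{lem:germ} it remains to evaluate $(Q_--Q_+)/\sigma$ at $u_+=u_-=0$.
There all the derivatives $\partial^i$ with $i>0$ vanish, so the ratio is $1$ and the
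exponential is $y^{-\rho/a}$. Its term of order $k+1$ in $\rho$ cancels the second
line of $Q(a)$, and the higher terms are regular at $y=1$. Thus
\[
Q(a)|_\fN=(-1)^{k+1}(k+1)!\,\frac{y^{2-s}}{(y-1)^{k+2}}
\sum_{j=0}^k\frac{(-\rho\log y)^j}{j!}\,a^{k-j}.
\]
Since $\big((-a_-)^m-a_+^m\big)/(a_++a_-)=-\sum_{i+l=m-1}a_+^i(-a_-)^l$, the result
is $G_k$. This holds for either ordering of the branches. So
$\delta P_k=\pm[G_k]$.

The sign comes only from the conventions for $\delta$, for coboundaries and for Gysin
maps. All of these are linear over the symmetric algebra, so the sign can be read off
from one untwisted example. Take the map $t=u_+u_-$ from $[\C^2/(\C^*)^2]$ to
$[\C/(\C^*)^2]$, for which $a_+$ and $a_-$ are constants. Replace $P_k$ by the class
$a_+a_-$ of the origin, and $\Theta$ by the lift $0$. Then $Q_+=-a_-$ and $Q_-=a_+$,
so $(Q_--Q_+)/\sigma=1$. The direct image of the origin is the origin, which is the
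Gysin image of $\eta$. The sign is therefore $+$. $\Box$

\section{$L_k$ constraints in all genera}\label{sec:end}

{\bf Proof of Theorem~\ref{thm:local}}: Apply $\Phi$ to Proposition~\ref{pro:res}. By
(\ref{eqn:bulk}), the left side gives the first term of (\ref{eqn:local}). By
Lemma~\ref{lem:node}, the right side gives one half of the integral over $\tM$ of
$\Gamma$ times a combination of the classes
$\psi_+^i\psi_-^l\,\ev_+^*c_1(X)^j\,\ev^*\Delta^p$ with $i+j+l=k-1$. The coefficient
of such a class is
\[
(-1)^{k+l}(k+1)!\,\Res_{y=1}\frac{y^{\,l+2-s-p}}{(y-1)^{k+2}}\,
\frac{(-\log y)^j}{j!}\,dy .
\]
The binomial theorem gives
\[
(-1)^{k+1}(k+1)!\,\Res_{y=1}\frac{y^{-b-\epsilon}\,dy}{(y-1)^{k+2}}
=\prod_{h=0}^k(b+h+\epsilon).
\]
Take $b=p+s-l-2$ and extract the coefficient of $\epsilon^j$. The coefficient above
is then $-(-1)^l[p+s-l-2]^k_j$. By (\ref{eqn:W}),
$\Phi([G_k])=-\frac12\int_{\tM}\Gamma\cdot W_k$, which proves (\ref{eqn:local}).
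$\Box$

\medskip
For example, let $X$ be a point, $g=n=k=1$ and $\Gamma=1$. Then $A=\cO(S_1)$,
$\pi_*P_1=3\psi_1$, $\tM$ is a point and $W_1=-1/4$. Equation (\ref{eqn:local}) gives
$\int_{\overline{\mathcal M}_{1,1}}\psi_1=1/24$.

\medskip\noindent
{\bf Proof of Theorem~\ref{thm:main}}: Let $X$ be compact K\"ahler. A class in
$H^{p,q}(X)$ is represented by a closed $(p,q)$-form. So it lifts to
$\mathbb H^{p+q}(X,\Omega^{\ge p})$, and the image of the lift in $H^q(X,\Omega^p)$
is the corresponding Dolbeault class. The $\psi$ classes and $\pi_*P_k$ are pulled
back from algebraic classes on the smooth stacks $B\C^*$ and $\fB$, so they lift in
the same way. Proposition~\ref{pro:compare} thus applies to products of all these
classes.

Consider such a product, of type $(a,b)$, on a moduli space of virtual dimension $m$.
Its virtual integral vanishes unless $a+b=2m$. If $a>m$, the product lifts to
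$\mathbb H^{2m}(\Omega^{\ge m+1})$, so the integral vanishes by
Proposition~\ref{pro:compare}. If $b>m$ it vanishes by complex conjugation, since the
virtual class is rational. So the integral can be non-zero only when $a=b=m$.

Now let $k\ge1$. By Lemma~\ref{lem:reform} and the last paragraph, $\Psi=0$ unless
$(g,n,\beta)$ is stable and $\Gamma$ has type $(v-k,v-k)$. In that case,
Proposition~\ref{pro:compare} applied to $M$ and $\tM$ identifies $-\Psi$ with the
left side of (\ref{eqn:local}), which is zero. Hence $L_kZ=0$.

The constraint $L_{-1}Z=0$ is the string equation. The constraint $L_0Z=0$ follows in
the usual way \cite{Ge} from the divisor and dilaton equations and the selection rule
$a=m$ just proved. $\Box$

\medskip
Finally, the cycle of a stable map varies continuously, is unchanged by forgetting a
marking, and is additive under cutting at a node. So the stable maps whose cycle lies
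in a given connected component of the cycle space form compact unions of components
of $M$ and of $\tM$, and these correspond under gluing. Lemma~\ref{lem:reform} and
the proof above apply to them without change. This gives the refinement stated in
Remark (2).

\end{document}
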